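# Large commuting varieties are not Frobenius split and do not have rational singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** The variety of commuting pairs of complex n×n matrices does not have rational singularities for n ≥ 21. For n ≥ 22 it is not Du Bois, and it is not F-injective in any positive characteristic. The same holds for its normalization. We also disprove Stark's conjecture that Quot schemes of points on surfaces have rational singularities, and show that the Kumar–Thomsen splitting theorem fails in every rank greater than one. Similar results hold for two-step nested Hilbert schemes, for the other classical Lie algebras of large rank, and for E₈. In the opposite direction, the commuting variety has rational singularities for n ≤ 8.

## 1. Introduction

We work over an algebraically closed field k. Let C(𝔤) ⊂ 𝔤×𝔤 be the scheme defined by [A,B] = 0, and put Cₙ = C(𝔤𝔩ₙ).

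Kumar and Thomsen [KT] proved that the Hilbert scheme of points of a smooth Frobenius split surface is Frobenius split in characteristic p > 2. The Hilbert scheme involves only cyclic modules. The local model for arbitrary modules of length n on a smooth surface is Cₙ, and it is natural to ask whether its singularities are similarly mild.

### Previous results

The scheme Cₙ is irreducible [MT], as is C(𝔤) for reductive 𝔤 in characteristic zero [R]. In characteristic zero, Ginzburg [G] proved that the normalization is Cohen–Macaulay. Sempliner and Yang [SY] recently proved that C(𝔤) itself is normal and Cohen–Macaulay in characteristic zero and in large characteristic. This settles the Artin–Hochster conjecture in those characteristics. The following stronger properties remained open.

* Stark [St, Conjecture 3.1] conjectured that the scheme Quotⁿ_S(𝓔) of length n quotients of a vector bundle on a smooth complex surface has rational singularities. He proved this for n = 2. The conjecture for all ranks is equivalent to Cₙ having rational singularities.
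* Kadyrsizova [Ka] proved that C₃ is F-pure. She conjectured F-purity for all n of the scheme of pairs with diagonal commutator, which would imply F-purity of the commuting variety.
* Ramkumar and Sammartano [RS] proved that the nested Hilbert schemes S^{[2,n]} have rational singularities. They asked about arbitrary two-step nested Hilbert schemes.

### New results

To treat all characteristics together, we use two abbreviations.

* **(R)** means rational singularities in characteristic 0, and F-rational in characteristic p.
* **(D)** means Du Bois in characteristic 0, and F-injective in characteristic p.

Frobenius split implies F-pure, which implies (D). The normalization of a scheme means that of its reduction.

**Theorem A.**

1. *In every characteristic, Cₙ fails (R) for n ≥ 21 and fails (D) for n ≥ 22. So do its reduction and its normalization.*
2. *In characteristic zero, the normalization of Cₙ has rational singularities for n ≤ 8. Hence, by [SY], so does Cₙ.*

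**Theorem B.** *Let S be any smooth quasiprojective surface, in any characteristic, and let 𝓔 be a vector bundle of rank r on S.*

1. *If r ≥ 2, then Quotⁿ_S(𝓔) fails (R) for n ≥ 57 and fails (D) for n ≥ 58. If r ≥ 5, these bounds improve to 21 and 22.*
2. *The nested Hilbert scheme S^{[m,n]}, of pairs Z ⊂ Z′ of lengths m and n, fails (R) and (D) if m ≥ 26 and n − m ≥ 26.*

*The same holds for the reductions and normalizations.*

**Theorem C.** *In characteristic zero, let 𝔤 be 𝔰𝔬_N with N ≥ 21, or 𝔰𝔭_N with N ≥ 20, or 𝔢₈. Then C(𝔤), its reduction and its normalization do not have rational singularities. Except possibly for 𝔰𝔬₂₂, they are not Du Bois.*

Thus all three questions above have negative answers. The negative results do not use [G] or [SY]. I do not know whether Cₙ has rational singularities for 9 ≤ n ≤ 20.

### The idea

List the monomials of k[x,y] as μ₁, μ₂, … in order of nondecreasing degree, and put

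$$\Delta_n=\det\big(\mu_j(x_i,y_i)\big)_{1\le i,j\le n},\qquad \delta(n)=\deg\Delta_n=\sum_{j\le n}\deg\mu_j .$$

The polynomial Δₙ is nonzero, alternating, and invariant under simultaneous translation of the points zᵢ = (xᵢ,yᵢ). Explicitly,

$$\delta\Big(\tfrac{j(j+1)}2+i\Big)=\tfrac{j^3-j}{3}+ij\qquad(0\le i\le j+1).\tag{1}$$

From Δₙ we construct a regular top form on the commuting variety. Its degree δ(n)+2n grows like n^{3/2}. We then degenerate commuting pairs to pairs with a single nonzero off-diagonal block. The freedom to move that block by conjugation lowers the order of the form by ⌊n²/4⌋, which produces a pole for large n.

Such determinants are central in Haiman's work [H]. Scala [Sc] used their vanishing order to show that the isospectral Hilbert scheme, a ramified cover of the smooth Hilbert scheme, is not log canonical for large n. Lemma 2 below is a variant of the Flenner–Watanabe a-invariant obstruction that takes a unipotent group action into account.

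## 2. Poles of top forms

Properties (R) and (D) are open, imply reducedness, and are local in the smooth topology. Reduction and normalization commute with smooth base change. We use these standard facts freely.

Varieties are integral. A *top form* on a variety X of dimension d is an element of Ω^d_{k(X)/k}. It is *regular* if it has no pole along any prime divisor of the normalization X^ν.

A *test divisor* for X is a prime divisor E on a smooth variety X′, together with a generically étale morphism f: X′ → X. Put

$$a_E(\omega)=1+\operatorname{ord}_E(f^*\omega).$$

The next lemma is essentially known; compare [KSS] and [Sm].

**Lemma 1.** *Let X be an irreducible component, with its reduced structure, of a scheme Z of finite type over k. Let ω be a regular top form on X and E a test divisor for X.*

* *If a_E(ω) ≤ 0, then Z fails (R) at every point of f(E).*
* *If a_E(ω) < 0, then Z fails (D) at every point of f(E).*

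Since f lifts to X^ν, the lemma applies equally to the reduction and the normalization of Z.

*Proof.* We may assume that Z is reduced and affine and meets f(E). Let ω_Z^• be its dualizing complex, and let M be the image of Γ(Z, h^{−d}ω_Z^•) in Ω^d_{k(X)/k}. This is a finite 𝒪(Z)-module. The trace map of the finite morphism X^ν → Z shows that ω ∈ M.

*Characteristic zero.* Let π: Z̃ → Z be a resolution that is an isomorphism over the smooth locus, such that the reduced preimage F of the singular locus is a simple normal crossing divisor. By properness, f lifts to Z̃ near the generic point of E.

If Z has rational singularities, then ω is regular on Z̃, so a_E(ω) > 0.

If Z is Du Bois, the descent triangle for the Du Bois complex gives a morphism Rπ_*𝒪(−F) → 𝒪_Z that is the identity on the smooth locus. Dualizing shows that elements of M have at most logarithmic poles along F. The pullback of such a form has at most a simple pole along E, so a_E(ω) ≥ 0.

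*Characteristic p.* The trace of Frobenius acts on M by the Cartier operator 𝖢, which commutes with generically étale pullback. On X′ it preserves regular forms and satisfies 𝖢(t^{pj}η) = t^j 𝖢(η). Taking t to be a local equation of E and j = ⌈a_E(η)/p⌉ − 1 gives

$$a_E(\mathsf C\eta)\ge a_E(\eta)/p.\tag{2}$$

If Z is F-injective, local duality gives 𝖢(M) = M. Since M is finite, a_E attains a minimum b on M. By (2), b ≥ b/p, so b ≥ 0.

If Z is F-rational, it is normal, so we may assume Z = X. Its canonical module M then has no nonzero proper 𝖢-stable submodule [Sm]. The submodule {η ∈ M : a_E(η) > 0} is stable by (2). It is nonzero because some nonzero function vanishes on f(E). Hence it equals M. ∎

Given an action ρ of 𝔾_m, a function or form φ has *weight* w if ρ(t)^*φ = t^w φ.

**Lemma 2.** *Let H = U ⋊ 𝔾_m act on an affine variety X, where U is connected unipotent and conjugation by ρ(t) has determinant t^κ on Lie U. Let ω be a U-invariant top form of weight w. Let Y ⊂ X be an H-stable closed subvariety of codimension e ≥ 0. Assume:*

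(a) *𝒪(X) is generated by homogeneous elements of weights ≥ −1, and the generators of weight −1 vanish on Y.*

(b) *At some y ∈ Y, the variety X is smooth, ω has neither a zero nor a pole, and Lie H → T_yX is injective.*

*Then there is a test divisor with*

$$a_E(\omega)=w-\kappa+e.$$

*If all weights in (a) are nonnegative and Y = X, then f(E) contains a 𝔾_m-fixed point.*

*Proof.* Condition (b) is open, so we may assume that Y is also smooth at y. Choose a smooth locally closed subvariety Σ through y whose tangent space is complementary to (Lie H)·y. Since (Lie H)·y ⊂ T_yY, it meets Y transversally at y. After shrinking, Σ is affine and has étale coordinates s₁,…,s_c such that s₁,…,s_e generate the ideal of Σ∩Y.

The map

$$\Phi:U\times\mathbb G_m\times\Sigma\to X,\qquad (u,t,s)\mapsto u\rho(t)s$$

is étale at (1,1,y). If du is an invariant volume form on U, then t^{−κ} du∧dt/t is a left invariant volume form on H. The form Φ^*ω is semi-invariant under left multiplication by H, with character t^w. Therefore

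$$\Phi^*\omega=h(s)\,t^{w-\kappa}\,du\wedge\frac{dt}{t}\wedge ds_1\wedge\dots\wedge ds_c.\tag{3}$$

By (b), we may shrink Σ so that h is a unit.

Let Σ′ ⊂ Σ×𝔸¹×𝔸^e be defined by sᵢ = t sᵢ′ for i ≤ e. It is a smooth variety with étale coordinates t, s₁′,…,s_e′, s_{e+1},…,s_c, and its open part t ≠ 0 is Σ×𝔾_m. The generators of weight −1 become divisible by t on Σ′. So Φ extends to a morphism f: U×Σ′ → X.

Let E be a component of {t = 0}. Substituting sᵢ = t sᵢ′ in (3) gives ord_E(f^*ω) = w − κ + e − 1. In the last situation of the lemma, f(E) contains points lim_{t→0} ρ(t)s, and these are fixed. ∎

## 3. Regular forms on commuting varieties

In this section, either G = GLₙ in any characteristic, or G is semisimple and adjoint in characteristic zero. Let T be a maximal torus, with Lie algebra 𝔱, dimension ℓ and Weyl group W. Let V be the product of the positive roots.

Put X = C(𝔤)_red. It is a variety of dimension dim 𝔤 + ℓ. The map

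$$q:G/T\times\mathfrak t\times\mathfrak t\to X,\qquad(g,x,y)\mapsto(\operatorname{Ad}_g x,\operatorname{Ad}_g y)$$

is generically étale. Put θ = dg∧dx∧dy, where dg is an invariant volume form on G/T.

For semisimple G, call Δ ∈ k[𝔱×𝔱] *alternating* if W acts on it by the sign character. For GLₙ, we mean a linear combination of the determinants Δ_D = det(μ(xᵢ,yᵢ))_{i, μ∈D}, where D is an ordered set of n monomials.

Let X_A and X_B be the open subsets of X where A, respectively B, is a regular element of 𝔤.

**Proposition 3.** *The set X° = X_A ∪ X_B is smooth, and its complement has codimension at least two. For every alternating Δ there is a unique top form ω_Δ on X with*

$$q^*\omega_\Delta=\Delta\,\theta .$$

*This form is regular and G-invariant. If Δ is homogeneous, then ω_Δ has weight deg Δ + 2ℓ under scaling of (A,B). The form ω_{V(x)} vanishes nowhere on X_A, and ω_{V(y)} vanishes nowhere on X_B.*

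*Proof.* There are equivariant polynomial maps P₁,…,P_ℓ: 𝔤 → 𝔤 whose values at any regular A form a basis of its centralizer. Their determinant on 𝔱 is a nonzero multiple of V. For GLₙ, take Pⱼ(A) = A^{j−1}. Otherwise take the gradients of basic invariants [Ko]. Writing B = Σ cⱼPⱼ(A) identifies X_A with the smooth variety 𝔤^{reg}×𝔸^ℓ.

Up to nonzero constants, q^*dA = V(x)² dg∧dx and dx∧dy = V(x) dx∧dc. So, after normalizing,

$$q^*(dA\wedge dc)=V(x)\,\theta .$$

The polynomial Δ(x, Σ cⱼPⱼ(x)) is anti-invariant in x. Hence

$$h_\Delta=\Delta\big(x,\textstyle\sum c_jP_j(x)\big)\big/V(x)$$

is a polynomial in (x,c) that is W-invariant in x. For GLₙ, the division can be carried out over ℤ for each Δ_D, so this holds in every characteristic. By Chevalley restriction, h_Δ is a polynomial in c and the invariants of A.

Thus ω_Δ = h_Δ dA∧dc is regular on X_A and has the required pullback. It is unique because q^* is injective on top forms. By symmetry and uniqueness it is also regular on X_B. Its invariance and weight can be read off from Δθ.

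For the codimension, partition 𝔤 into its finitely many decomposition classes, which for 𝔤𝔩ₙ are the Jordan types. Let 𝔩 be the centralizer of the semisimple part of A, with centre 𝔷(𝔩). The class of A has dimension dim G·A + dim 𝔷(𝔩). So the commuting pairs with first entry in this class form an irreducible set of dimension dim 𝔤 + dim 𝔷(𝔩).

If A is not regular, this set has codimension at least two unless 𝔩 has semisimple rank one and A is semisimple. In that case a general B ∈ 𝔩 is regular in 𝔤. ∎

## 4. Proofs of Theorems A(1) and C

### Matrices

Let ω = ω_{Δₙ}. Write matrices in blocks of sizes ⌊n/2⌋ and ⌈n/2⌉. Let 𝔾_m act on both A and B by

$$\rho(t)\begin{pmatrix}M_{11}&M_{12}\\M_{21}&M_{22}\end{pmatrix}=\begin{pmatrix}tM_{11}&M_{12}\\t^2M_{21}&tM_{22}\end{pmatrix}.$$

This is scaling by t composed with conjugation by diag(t⁻¹I, I). So it preserves X, all coordinates have nonnegative weight, and ω has weight δ(n)+2n.

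Let U be generated by the translations (A,B) ↦ (A+c₁I, B+c₂I) and by conjugation with matrices I+N, where N is supported in the lower left block. The form ω is U-invariant. Conjugation by ρ(t) multiplies c₁, c₂ and N by t. Hence κ = ⌊n²/4⌋ + 2.

We check that Lie H → T_{(A,B)}X is injective when A has distinct eigenvalues and n ≥ 2. Let (N,c₁,c₂,τ) lie in the kernel, with τ ∈ Lie 𝔾_m. It moves the joint eigenvalue (xᵢ,yᵢ) by (τxᵢ+c₁, τyᵢ+c₂), so τ = c₁ = c₂ = 0. Then N is nilpotent and commutes with A, so N = 0.

Lemma 2 with Y = X gives a test divisor with

$$\boxed{\,a_E(\omega)=\delta(n)+2n-2-\lfloor n^2/4\rfloor\,}\tag{4}$$

For n = 21 this is 70 + 40 − 110 = 0. For n = 22 it is 76 + 42 − 121 = −3.

The right side of (4) is strictly decreasing for n ≥ 21. Indeed, j = deg μ_{n+1} satisfies j ≥ 6 and n ≥ j(j+1)/2 ≥ 7j/2. So the increment j + 2 − ⌊(n+1)/2⌋ is negative. Lemma 1 now proves Theorem A(1). ∎

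Lemma 1 also applies to any scheme having the commuting variety as a component. In particular, the diagonal commutator scheme of [Ka] is not F-injective for n ≥ 22. Moreover f(E) is stable under translations, so it meets GLₙ×GLₙ. Thus Theorem A(1) holds for the representation scheme Hom(ℤ², GLₙ) too.

### Other Lie algebras

**Proposition 4.** *Let 𝔤 be semisimple of rank ℓ in characteristic zero. Let 𝔤 = 𝔤₋₂ ⊕ ⋯ ⊕ 𝔤₂ be the grading defined by a cocharacter λ of T, and let Δ ≠ 0 be homogeneous and alternating. Then some test divisor satisfies*

$$a_E(\omega_\Delta)\le \deg\Delta+2\ell-\dim\mathfrak g_1 .$$

*Proof.* Let ρ(t) = t·Ad λ(t)⁻¹ and U = exp(𝔤₋₁ ⊕ 𝔤₋₂). Coordinates on 𝔤ᵢ have weight 1 − i, and

$$w=\deg\Delta+2\ell,\qquad \kappa=\dim\mathfrak g_1+2\dim\mathfrak g_2.$$

Consider the subset of X where the 𝔤₂-components of A and B vanish. It is stable under the connected group H, and hence so are its irreducible components. Let Y be a component containing 𝔱×𝔱. By Krull's theorem, its codimension satisfies e ≤ 2 dim 𝔤₂.

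Condition (a) of Lemma 2 holds by construction. Condition (b) holds at a general point of 𝔱×𝔱. Such a point lies in X_A and has Δ ≠ 0. If an element of Lie H kills it, the variation of a nonvanishing homogeneous invariant of A shows that its 𝔾_m-component is zero. What remains is a nilpotent element centralizing A, so it is zero.

Lemma 2 now gives the inequality. ∎

*Proof of Theorem C.* We use the standard coordinates for root systems.

In types B_ℓ and C_ℓ, let Δ be the determinant formed from the first ℓ monomials of odd degree. In type D_ℓ, use the first ℓ monomials of even degree. These determinants transform by the sign character of the respective Weyl groups.

The group W(E₈) has a unique irreducible character φ of dimension 4480, and φ occurs in the degree 16 polynomials on 𝔱. It is φ_{4480,16} in [C, §13.2]. By uniqueness, φ^*⊗sgn ≅ φ, so φ⊗φ contains sgn. This gives a nonzero alternating Δ of degree 32.

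| Type | λ | dim 𝔤₁ | Bound in Proposition 4 |
|---|---|---|---|
| B_ℓ | (1^s, 0^{ℓ−s}), s = ⌈ℓ/2⌉ | ℓ(ℓ+1)/2 | ℓ = 10: 34 + 20 − 55 = −1 |
| C_ℓ | (½,…,½) | ℓ(ℓ+1)/2 | ℓ = 10: 34 + 20 − 55 = −1 |
| D_ℓ | (1^s, 0^{ℓ−s}), s = ⌊ℓ/2⌋ | 2⌊ℓ²/4⌋ | ℓ = 11: 38 + 22 − 60 = 0 |
| E₈ | (2,0,…,0) | 64 | 32 + 16 − 64 = −16 |

In the classical types, passing from ℓ to ℓ+1 increases deg Δ by at most √(4ℓ+1) and increases dim 𝔤₁ by at least ℓ. So the bound is strictly decreasing for ℓ ≥ 10. Apply Lemma 1. ∎

## 5. Proof of Theorem B

### Quot schemes of the plane

The scheme Quotⁿ_{𝔸²}(𝒪^r) is the free quotient by GLₙ of the open subset of Cₙ×(kⁿ)^r where the vectors v₁,…,v_r generate kⁿ under A and B.

Choose a set F of n monomials μeⱼ in k[x,y]^r of smallest possible degrees, and let δ_r(n) be the sum of their degrees. Put

$$f_F=\det\big(\mu(A,B)v_j\big)_{\mu e_j\in F}.$$

Let Q be the reduced affine chart of the Quot scheme on which F is a basis of the quotient. Using F as a frame gives

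$$\{f_F\ne0\}\cong GL_n\times Q,$$

where the left side is a nonempty open subset of X×(kⁿ)^r. In particular, Q is a variety.

The form

$$f_F^{-r}\;\omega_{\Delta_n}\wedge dv_1\wedge\dots\wedge dv_r\tag{5}$$

is regular and GLₙ-invariant on this open set. So it equals dγ∧η, where dγ is a bi-invariant volume form on GLₙ and η is a regular top form on Q.

Let 𝔾_m scale (A,B) and let U = 𝔾_a² translate (A,B), both fixing the vⱼ. These actions multiply the frame on the right by diagonal and unitriangular matrices respectively, independent of the point of Q. So they preserve Q and dγ. By (5), η is U-invariant of weight δ(n) + 2n − rδ_r(n).

The ring 𝒪(Q) is generated by the matrix entries of A and B in the basis F. The coefficient of b′ in Ab or Bb has weight 1 + deg b − deg b′. If this number is negative, then xb and yb belong to F and differ from b′, so the coefficient is zero. Thus 𝒪(Q) is nonnegatively graded.

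At a quotient supported at n ≥ 2 distinct points, scaling and the two translations move the support in independent directions. Lemma 2 applies with Y = Q and κ = 2, and gives

$$a_E(\eta)=\delta(n)+2n-2-r\,\delta_r(n).$$

| (r,n) | δ(n) | δ_r(n) | a_E(η) |
|---|---|---|---|
| (2,57) | 350 | 231 | 0 |
| (2,58) | 360 | 238 | −2 |
| (5,21) | 70 | 22 | 0 |
| (5,22) | 76 | 24 | −2 |

By Lemmas 1 and 2, the asserted failures occur in these four cases at a 𝔾_m-fixed quotient. Such a quotient is supported at the origin.

### Nested Hilbert schemes of the plane

Consider the affine chart of (𝔸²)^{[m,n]} on which μ₁,…,μ_m is a basis of 𝒪_Z and μ₁,…,μₙ is a basis of 𝒪_{Z′}. It is closed in a product of two charts of the preceding kind with r = 1. So it is nonnegatively graded and stable under translations.

Let N be the irreducible component of this chart whose general point has Z′ reduced. The expression

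$$\eta=\frac{\Delta_m(z_1,\dots,z_m)\,\Delta_{n-m}(z_{m+1},\dots,z_n)}{\Delta_n(z_1,\dots,z_n)}\;\bigwedge_{i=1}^n(dx_i\wedge dy_i)$$

is invariant under S_m×S_{n−m}, so it defines a top form on N. We claim that η is regular.

The punctual Hilbert scheme of length j is irreducible of dimension j − 1 in every characteristic [P]. It follows that, for j ≥ 3, the nested pairs of lengths i ≤ j supported at a fixed point have dimension at most 2j − 4. This is clear for i = 0, 1, j. For 2 ≤ i < j, they form a proper closed subset of an irreducible product of dimension i + j − 2 ≤ 2j − 3.

Hence a point of Z′ of multiplicity at least three imposes codimension at least two in N. Each double point imposes codimension one. Since η is visibly regular where Z′ is reduced, it remains to treat the case of one double point with all other points simple.

Relabel the colliding points as 1 and 2. After a linear change of coordinates, the double point deforms as

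$$\big((x-x_1)(x-x_2),\;y-c_0-c_1x\big).$$

Then dx₁dx₂dy₁dy₂ = ±(x₁−x₂) dx₁dx₂dc₀dc₁. Since μ₁,…,μₙ is a basis of 𝒪_{Z′}, the determinant Δₙ is x₁−x₂ times a unit. Therefore

$$\eta=(\text{unit})\cdot\Delta_m\Delta_{n-m}\;dx_1\,dx_2\,dc_0\,dc_1\prod_{i\ge3}dx_i\,dy_i .$$

If exactly one of the colliding points belongs to Z, these are étale coordinates on N, and η is regular. Otherwise x₁, x₂ must be replaced by x₁+x₂, x₁x₂. In that case the Jacobian x₁−x₂ divides Δ_mΔ_{n−m}, so η is again regular. This proves the claim.

The form η is translation invariant. Lemma 2 applies as before and gives

$$a_E(\eta)=\delta(m)+\delta(n-m)-\delta(n)+2n-2.$$

For (m,n) = (26,52) this equals 100 + 100 − 303 + 102 = −1. So (R) and (D) fail at a nested pair supported at the origin.

### Other ranks, surfaces and lengths

Near a quotient module M, the scheme Quotⁿ_{𝔸²}(𝒪^r) is smoothly equivalent to Cₙ near a pair representing M. A module generated by r elements is also generated by r+1 elements. So the failures persist when r increases.

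At a point of S, choose étale coordinates and trivialize 𝓔. This identifies the complete local rings of our moduli schemes, at objects supported at that point, with those for the plane. By Artin approximation they have common étale neighbourhoods.

Finally, adding simple points with disjoint supports multiplies the moduli scheme étale locally by a smooth variety. This gives all the stated lengths and proves Theorem B. ∎

## 6. Proof of Theorem A(2)

Let k have characteristic zero, let n ≤ 8, and put X = (Cₙ)_red. The variety X^ν is Cohen–Macaulay [G]. By Kempf's criterion [KM, Lemma 5.12], it suffices to show that every regular top form ω stays regular on a resolution.

For a divisorial valuation v = ord_E, write a_v = a_E. We must prove a_v(ω) > 0 whenever v has a centre on X.

### Step 1. Reduction to the forms ω_Δ

Let Γ ⊂ X×Hilbⁿ(𝔸²) be the closure of the graph of the rational map (A,B) ↦ Spec k[A,B]. The projection Γ → X is proper. It is an isomorphism over the locus of pairs with a cyclic vector, and this locus contains X°. We claim that Γ∖X° has codimension at least two in Γ. By Proposition 3, only the part over noncyclic pairs needs checking.

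Consider commuting nilpotent pairs of size j in which A has a given Jordan type with b blocks. The nilpotent elements of the centralizer algebra of A form an irreducible subset of codimension b, as one sees by passing to its semisimple quotient. So these pairs form an irreducible set of dimension j² − b.

For b = 1, all of these pairs are cyclic. For b = 2, a general one is cyclic, since a monomial quotient of k[x,y] gives a cyclic example. Thus nilpotent pairs have dimension j² − 1, and the noncyclic ones have dimension at most j² − 3.

Now fix the multiplicities n₁,…,n_s of the joint eigenvalues. The noncyclic pairs with these multiplicities have dimension at most

$$\Big(n^2-\sum n_i^2\Big)+2s+\sum(n_i^2-1)-2=n^2+s-2.$$

The fibres of Γ over them lie in Hilbert–Chow fibres, which have dimension n − s. The total is at most n² + n − 2, which proves the claim.

Let L be the pullback to Γ of the determinant of the tautological bundle. It is generated by the sections s_D = ⋀_{μ∈D} μ, and s_D/s_{D′} = Δ_D/Δ_{D′}. On X_A it is generated by 1∧x∧⋯∧x^{n−1}, and similarly on X_B. By Proposition 3, the assignment s_D ↦ ω_{Δ_D} therefore identifies L with the canonical bundle on X°.

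By the claim, a regular form ω extends to a section of L on Γ^ν. Some s_D generates L at the centre of v on Γ^ν. Hence a_v(ω) ≥ a_v(ω_{Δ_D}).

### Step 2. The forms ω_Δ

Extend v to a divisorial valuation v′ of the function field of G/T×𝔱×𝔱. In characteristic zero, a_{v′}(q^*ω) equals a_v(ω) times the ramification index. So it suffices to prove a_{v′}(Δθ) > 0 for every alternating Δ.

The entries of A and B have nonnegative valuation, and hence so do their eigenvalues. Replacing A by A+cB for general c ∈ k, we may assume

$$v'(x_i-x_j)\le v'(y_i-y_j)\quad\text{for all }i\ne j.\tag{6}$$

Let 𝓜 → (𝔸²)ⁿ be the Fulton–MacPherson modification [FM]. It is proper and birational, 𝓜 is smooth, and its boundary has simple normal crossings. The boundary components E_I are indexed by the subsets I ⊂ {1,…,n} with |I| ≥ 2. We use three facts.

* The valuation of E_I is the order of vanishing along the diagonal where the points indexed by I coincide. So dx∧dy has order 2|I| − 3 along E_I.
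* The polynomial Δ has order at least δ(|I|) along E_I, because its Taylor expansion at a point of that diagonal is alternating in those points.
* The ideal (xᵢ−xⱼ, yᵢ−yⱼ) pulls back to the ideal of the sum of the E_I with I ⊃ {i,j}. By (6), xᵢ−xⱼ generates this ideal near the centre of v′.

Let 𝔤̃ be the variety of pairs consisting of a matrix A and a complete flag that it preserves. The eigenvalue map 𝔤̃ → 𝔱 is smooth with irreducible fibres. The map 𝔤̃ → 𝔤 has ramification divisor V(x) = 0. So dA/V(x) is a nowhere vanishing volume form on 𝔤̃, equal to V(x) dg∧dx on the birational model G/T×𝔱.

The smooth variety 𝒫 = 𝔤̃ ×_𝔱 𝓜 is birational to G/T×𝔱×𝔱, and v′ has a centre on it. Write E_I also for the preimage in 𝒫. Near the centre of v′, the three facts give

$$\operatorname{div}(\Delta\theta)\ \ge\ \sum_I \beta(|I|)\,E_I,\qquad \beta(s)=\delta(s)+2s-3-\binom s2 .$$

For s = 2,…,8, the values of β(s) are 1, 2, 3, 3, 2, 1, −1.

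If n ≤ 7, the form Δθ is therefore regular at the centre of v′, and a_{v′}(Δθ) > 0.

If n = 8, the form has at worst a simple pole along the single smooth prime divisor E = E_{\{1,…,8\}}. Hence a_{v′}(Δθ) > 0 unless v′ = ord_E. It remains to exclude this valuation.

At the generic point of E, the matrix A is a regular element of 𝔤. If the entries of B had no pole along E, we could write B = Σ cⱼA^j with ord_E(cⱼ) ≥ 0. Then yᵢ = Σ cⱼxᵢ^j, so the second divided difference

$$\frac{\det(1,x_i,y_i)_{i=1,2,3}}{\prod_{1\le i<j\le3}(x_j-x_i)}$$

would have nonnegative order along E. Its order is 2 − 3 = −1. Thus v′ ≠ ord_E, which completes the proof. ∎

By smooth equivalence and [SY], Stark's conjecture therefore holds in every rank for n ≤ 8.
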